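\documentclass{amsart}
\usepackage{amssymb,amsmath}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{expl}[thm]{Example}

\newcommand{\diff}{\mathrm{diff}}
\newcommand{\emb}{\mathrm{emb}}
\newcommand{\haut}{\mathrm{haut}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\Or}{\mathrm{O}}
\newcommand{\FI}{\mathsf{FI}}
\newcommand{\sph}{\mathrm{sph}}
\newcommand{\rad}{\mathrm{rad}}
\newcommand{\ct}{\mathrm{ct}}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\lra}{\longrightarrow}
\newcommand{\nat}{\,\natural\,}

\title{Homological stability for arbitrary connected sums}
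\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The classifying spaces of the diffeomorphism groups of connected sums of $g$ copies of $S^n\times S^n$ are known to satisfy homological stability in $g$. We show that, with rational coefficients, $S^n\times S^n$ can be replaced by any closed simply connected manifold of dimension at least $6$. A further simply connected summand can be added, subject to one sign condition on intersection forms. Without that condition stability can fail, because spaces of modular forms grow with the weight.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Main result}
Let $M$ and $N$ be closed, oriented, simply connected smooth manifolds of dimension $d$. Let $X_g$ be the complement of an open disk in the connected sum of $M$ and $g$ copies of $N$. Extending diffeomorphisms by the identity gives maps
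\[ B\diff_\partial(X_g)\lra B\diff_\partial(X_{g+1}). \]
The pair $(M,N)$ \emph{satisfies homological stability} if, for each $q$, these maps induce isomorphisms in $H_q$ for all sufficiently large $g$.

Galatius and Randal-Williams \cite{GRW} proved stability for $N=S^n\times S^n$ with $n\ge3$. Perlmutter \cite{Pe} proved it for $N=S^p\times S^q$ with $p<q<2p-2$, when $M$ is $(q-p+2)$-connected. Their proofs make embedded copies of $N$ disjoint by versions of the Whitney trick, and this confines them to special, highly connected summands. For a general $N$ the question has remained open, as far as we know even with rational coefficients. We answer it for rational coefficients.

A rational homology class is \emph{spherical} if it lies in the image of the rational Hurewicz map. We call $(M,N)$ \emph{discordant} if $d$ is divisible by $4$, the intersection form on the spherical classes in $H_{d/2}(N;\QQ)$ is semidefinite and nonzero, and some spherical class in $H_{d/2}(M;\QQ)$ has a self-intersection number of the opposite sign.

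\begin{thm}\label{thm-main}
Let $d\ge6$. If $(M,N)$ is not discordant, then it satisfies homological stability with rational coefficients.
\end{thm}

\begin{cor}
Let $d\ge6$. Rational homological stability holds for every $N$ if $M=S^d$. It holds for every $M$ and every $N$ if $d$ is not divisible by $4$.
\end{cor}

\begin{proof}
None of these pairs is discordant.
\end{proof}

\begin{expl}
If $N$ is $\mathbb CP^n$ with $n\ge3$, or a simply connected compact Lie group of dimension at least $6$, then theorem~\ref{thm-main} applies with any $M$. If $N=\mathbb HP^2$, it applies with $M=S^8$ but not with $M=S^4\times S^4$.
\end{expl}

The hypothesis in theorem~\ref{thm-main} cannot be dropped.

\begin{thm}\label{thm-fail}
For every $k\ge2$ there are closed $(2k-1)$-connected manifolds $M$ and $N$ of dimension $4k$, and a constant $c$, such that
\[ \dim H_4(B\diff_\partial(X_g);\QQ)\ge g/3-c\qquad\text{for all }g. \]
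\end{thm}

Part of our argument works over $\ZZ$. It removes the restriction on $p$ and $q$ in Perlmutter's theorem when $M$ is a sphere.

\begin{thm}\label{thm-int}
Let $2\le p<q$ and $p+q\ge6$. Then $(S^{p+q},S^p\times S^q)$ satisfies homological stability with integer coefficients.
\end{thm}

\begin{rem}
The model for all such statements is Harer's theorem on surfaces \cite{Ha}. Hatcher and Wahl \cite{HW} allow arbitrary summands for mapping class groups of $3$-manifolds. In dimension $4$ stability fails, as Konno and Lin \cite{KL} show by gauge theory. In high dimensions Tillmann \cite{Ti} allows arbitrary summands, but only for the groups of diffeomorphisms which permute the summands.

For block diffeomorphisms and homotopy automorphisms, rational stability theorems are known for certain products of spheres \cite{BM,Gr,Sto}. Lindell and Saleh \cite{LiSa} prove representation stability for the higher rational homotopy groups of homotopy automorphisms of connected sums. This is a homotopical precursor of theorem~\ref{thm-thin} below.
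\end{rem}

\subsection{Overview}
We start from an idea of Weiss \cite{We}. A diffeomorphism group maps to a space of embeddings which manifold calculus can describe, provided the handles being embedded have index at most $d-3$. The price is a fiber about which little is known, in his case the diffeomorphism group of a disk. Weiss compares this description with parametrized surgery in order to learn about the disk.

We go the other way. Parametrized surgery is not available for a general $N$. But the unknown fiber is essentially independent of $g$, while each layer of the Taylor tower involves only a bounded number of summands at a time.

Section~\ref{sec-fi} makes these notions precise and reduces theorem~\ref{thm-main} to two statements. Section~\ref{sec-calc} proves the first, on the higher homotopy groups of $\diff_\partial(X_g)$. Section~\ref{sec-arith} proves the second, on the mapping class group. Section~\ref{sec-compl} proves theorems~\ref{thm-fail} and~\ref{thm-int}.

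\subsection{Credits and limitations}
Weiss's idea was combined with arithmetic groups by Kupers \cite{Ku} and by Kupers and Randal-Williams \cite{KRW}. Reducing to handles of index at most $2$ is a device of \cite{BKK,KK}. Serre class arguments for spaces indexed by finite sets appear in \cite{KuM}. Passing from polynomial coefficient systems to stability goes back to Dwyer \cite{Dw}, and using the transfer for this purpose to Church \cite{Ch}.

We obtain no explicit stable range. We do not treat $d=5$, we do not prove integral stability for general $N$, and we do not claim that stability fails for every discordant pair. From now on $d\ge6$.

\section{Connected sums indexed by finite sets}\label{sec-fi}

\subsection{The manifolds and their automorphisms}\label{subsec-mfds}
Let $\FI$ be the category of finite sets and injections. Functors from $\FI$ to abelian groups or vector spaces, to groups, and to the homotopy category of based spaces are called \emph{$\FI$-modules}, \emph{$\FI$-groups} and \emph{$\FI$-spaces}. We often suppress the variable.

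Let $P_0$ and $P$ be compact oriented $d$-manifolds, each with a chosen $(d-1)$-disk in its boundary. For a finite set $S$, form
\[ P_S=P_0\nat P^{\natural S} \]
by gluing copies of $P$ to disjoint small round disks inside the chosen disk of $P_0$. We can move the small disks by translations, using isotopies of $P_0$ supported near the chosen disk. An injection $S\to T$ then gives an embedding $P_S\to P_T$. It is well defined and functorial up to isotopy, because the ordered configuration spaces of $\RR^{d-1}$ are simply connected. Therefore $S\mapsto B\diff_\partial(P_S)$ is an $\FI$-space.

When $P_0$ and $P$ are the complements of open disks in $M$ and $N$, we write $X_S$ for $P_S$ and put
\[ G_S=\diff_\partial(X_S),\qquad \Pi_S=\pi_0G_S. \]

\begin{lem}\label{lem-inner}
A permutation of $S$ acts on $G_S$ by an automorphism which is homotopic, through homomorphisms, to an inner one. In particular it acts trivially on the homology of $BG_S$.
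\end{lem}

\begin{proof}
It acts by conjugation with a diffeomorphism $\tau$ of $X_S$ which need not fix the boundary. The restriction of $\tau$ to the boundary is the same as in the case $N=S^d$. In that case the summands are half-disks which can be shrunk away, and $\tau$ is isotopic to the identity. So $\tau|_{\partial X_S}$ is always isotopic to the identity, and $\tau$ is isotopic to an element of $G_S$.
\end{proof}

\subsection{Tame vs.\ thin}
An $\FI$-module $F$ is finitely generated if its values are finitely generated and, for some $c$, every $F_S$ is spanned by the images of the $F_{S'}$ with $S'\subset S$ and $|S'|\le c$. Over $\ZZ$ or a field, submodules of finitely generated $\FI$-modules are finitely generated \cite{CEFN}. So are tensor products and, by taking resolutions, $\mathrm{Tor}$ groups.

Small sets play no role for us. We allow objects to be defined only on sets of sufficiently large cardinality, and take them to be trivial on the others.

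\begin{defn}
An $\FI$-module is \emph{tame} if it becomes finitely generated when its values on sets below some cardinality are replaced by zero. An $\FI$-group is \emph{tame} if it has a finite subnormal series of $\FI$-subgroups whose quotients are tame $\FI$-modules over $\ZZ$.
\end{defn}

Tameness passes to subobjects, quotients and extensions.

\begin{lem}\label{lem-serre}
In \textup{(i)} and \textup{(ii)}, $F$ is a tame $\FI$-module, over $\ZZ$ or $\QQ$, with a compatible action of the fundamental group of the $\FI$-space in question.
\begin{itemize}
\item[(i)] Let $Y$ be a CW-space of finite type with one $0$-cell, and let $I$ be a finite disjoint union of representable $\FI$-sets. Then $H_q(Y^I;F)$ is tame.
\item[(ii)] If a connected $\FI$-space $Z$ has tame homotopy groups, then $H_q(Z;F)$ is tame.
\item[(iii)] If a simply connected $\FI$-space has tame integral homology groups, then it has tame homotopy groups.
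\end{itemize}
\end{lem}

\begin{proof}
(i) A $q$-cell of $Y^{I(S)}$ involves at most $q$ of the factors. So the cellular chain groups are tensor products of $F$ with finitely generated $\FI$-modules.

(ii) Suppose first that $Z=K(A,j)$. Choose a simplicial resolution of $A$ by finitely generated free $\FI$-modules $A_s$. Each $K(A_s,j)$ has the form $K(\ZZ,j)^I$. Now use (i) and the spectral sequence of a simplicial space. In general, take the covers of $Z$ given by the subnormal series of $\pi_1$, followed by the connective covers. Each of these fibers over an Eilenberg--MacLane space of the kind just treated, with the next one as fiber. Use descending induction and the Serre spectral sequence.

(iii) Let $Z\langle j\rangle$ be the $j$-connected cover. Use $\pi_jZ=H_j(Z\langle j-1\rangle;\ZZ)$, the fibration $K(\pi_jZ,j-1)\to Z\langle j\rangle\to Z\langle j-1\rangle$, part (ii), and induction on $j$.
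\end{proof}

We also need a class of modules which can contain an unknown constant part. For an $\FI$-group $\Pi$, a \emph{$\Pi$-module} is an $\FI$-module over $\QQ$ with a compatible action of $\Pi$. We identify two modules, or two morphisms, if they agree on all large sets. This gives an abelian category.

\begin{defn}
A $\Pi$-module is \emph{thin} if it has a finite filtration with quotients $F\otimes A$, where $F$ is a tame $\Pi$-module and $A$ is a constant vector space, of any dimension, with trivial action.
\end{defn}

\begin{lem}\label{lem-thin}
The class of thin $\Pi$-modules is closed under extensions, tensor products, kernels and cokernels. If all permutations act trivially on a thin module, then its structure maps are isomorphisms on large sets.
\end{lem}

\begin{proof}
Extensions and tensor products are clear. If $F$ is tame, then the number of irreducible summands of $F_S$, as a representation of the symmetric group, is eventually constant \cite[Thm.~1.13]{CEF}. This number is additive, so tame modules have finite length. Hence thin modules have finite filtrations with \emph{basic} quotients $F\otimes A$, where $F$ is tame and simple.

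Let $\varphi\colon F\otimes A\to F'\otimes A'$ be a morphism of basic modules. After truncation, $F$ and $F'$ are finitely generated with injective structure maps, and $\varphi$ is defined on all sets. It then amounts to a linear map $A\to\hom(F,F')\otimes A'$, where $\hom(F,F')$ is finite dimensional. If $F$ and $F'$ are not isomorphic in our category, then $\varphi=0$. Otherwise we may assume $F=F'$. Then $E=\hom(F,F)$ is a division algebra, and $\varphi$ is obtained by tensoring $F$ over $E$ with an $E$-linear map $E\otimes A\to E\otimes A'$. In both cases the kernel and cokernel are basic or zero.

For a general morphism, use the snake lemma and induction, first on the length of the filtration of the target and then on that of the source. This shows that the kernel and cokernel are thin, with filtrations no longer than those of the source and target respectively.

By the five lemma, it suffices to prove the last statement for tame $F$. All injections $S\to T$ induce the same map, so finite generation makes this map surjective for large $S$. A sequence of surjections of finite dimensional vector spaces consists eventually of isomorphisms.
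\end{proof}

\begin{defn}
An $\FI$-group $\Pi$ is \emph{good} if $H_q(\Pi;F)$ is tame for every $q$ and every tame $\Pi$-module $F$.
\end{defn}

A subgroup of $\GL_n(\QQ)$ is \emph{arithmetic} if it is commensurable with the group of integral points of its Zariski closure. Such a group has a classifying space of finite type. Its images under morphisms of algebraic groups, and its intersections with algebraic subgroups, are again arithmetic.

\begin{lem}\label{lem-good}
An extension of good $\FI$-groups is good. An $\FI$-group is good if it has a good $\FI$-subgroup whose index is finite on each set. The following are good:
\begin{itemize}
\item[(i)] tame $\FI$-groups, and $\FI$-groups with finite values;
\item[(ii)] $S\mapsto K^S$, for an arithmetic group $K$;
\item[(iii)] $\FI$-groups whose values are arithmetic subgroups of a fixed $\GL_n(\QQ)$ and whose structure maps are the inclusions.
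\end{itemize}
\end{lem}

\begin{proof}
For extensions use the Hochschild--Serre spectral sequence. For subgroups of finite index, the transfer shows that the induced map in homology is onto. Parts (i) and (ii) now follow from lemma~\ref{lem-serre}. In (iii) the dimension of the Zariski closure is eventually constant. So there is a constant arithmetic $\FI$-subgroup of finite index, and lemma~\ref{lem-serre}(i) applies to it.
\end{proof}

\subsection{A reduction}

\begin{thm}\label{thm-thin}
For $q\ge1$ the $\Pi$-module $\pi_q(G_S)\otimes\QQ$ is thin.
\end{thm}

\begin{thm}\label{thm-good}
If $(M,N)$ is not discordant, then $\Pi$ is good.
\end{thm}

\begin{proof}[Deducing theorem~\ref{thm-main} from these]
Let $Z_S$ be the universal cover of $BG_S$. The rational homology of $K(\pi_jZ_S,j)$ consists of symmetric or exterior powers of $\pi_j(Z_S)\otimes\QQ$. These are summands of tensor powers, so they are thin. Descending induction over the connective covers shows that each $H_b(Z_S;\QQ)$ is a thin $\Pi$-module.

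Since $\Pi$ is good, $H_a(\Pi;-)$ takes thin $\Pi$-modules to thin modules for the trivial $\FI$-group. The spectral sequence
\[ H_a(\Pi_S;H_b(Z_S;\QQ))\Longrightarrow H_{a+b}(BG_S;\QQ) \]
now shows that $H_q(BG_S;\QQ)$ is thin. Apply lemma~\ref{lem-inner} and the last statement of lemma~\ref{lem-thin}.
\end{proof}

\section{Manifold calculus and homotopy groups}\label{sec-calc}

\subsection{Spaces of embeddings}
Let $P_0$ and $P$ be as in section~\ref{subsec-mfds}, and simply connected. Let $K_0\subset P_0$ and $K\subset P$ be compact submanifolds of codimension zero, with corners, lying away from the chosen disks. Suppose that each is built from a collar on its intersection with the ambient boundary by attaching handles of index at most $d-3$. Put
\[ K_S=K_0\sqcup(S\times K)\subset P_S. \]
Let $\emb_\partial(K_S,P_S)$ be the space of embeddings which fix $K_S\cap\partial P_S$, based at the inclusion. It is an $\FI$-space, by extension with the inclusion on new summands.

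\begin{prop}\label{prop-emb}
For $q\ge1$ the $\FI$-group $\pi_q\emb_\partial(K_S,P_S)$ is tame.
\end{prop}

\begin{proof}
Let $T_k$ be the $k$-th Taylor approximation. The map from the embedding space to $T_k$ is $(k+4-d)$-connected, whatever $S$ is \cite{GW,GK}. So it suffices to treat $T_1$ and the homotopy fibers of the maps $T_k\to T_{k-1}$.

By \cite{We99}, each of these is a space of sections over the space $C_k(K_S)$ of unordered configurations of $k$ points. The sections are prescribed near the fat diagonal and where a point is near $\partial P_S$. The fiber $\Phi_x(P_S)$ over a configuration $x$ is the frame bundle of $P_S$ if $k=1$. For $k\ge2$ it is the total homotopy fiber of the cube $y\mapsto\emb(y,P_S)$, where $y\subset x$, and it is simply connected. For $S\subset T$, the induced map of section spaces uses $\Phi_x(P_S)\to\Phi_x(P_T)$ over configurations $x\subset K_S$, and the base section over all other configurations.

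Fix $x\subset K_{S_0}$ and let $S=S_0\sqcup S'$. The complement of $j$ interior points in $P_S$ is homotopy equivalent to the wedge of $P_S$ and $j$ spheres $S^{d-1}$. It is simply connected and has tame homology as a functor of $S'$. By lemma~\ref{lem-serre}(iii) it has tame homotopy groups. The Fadell--Neuwirth fibrations and long exact sequences show that $\Phi_x(P_S)$ has tame homotopy groups as a functor of $S'$.

The base $C_k(K_S)$ is a disjoint union of products $C_{k_0}(K_0)\times\prod_{s\in S}C_{k_s}(K)$. Each factor, relative to the part where sections are prescribed, has the homotopy type of a finite CW-pair. Use the product cell structures. Then injections take cells to cells, each cell involves at most $k$ elements of $S$, and there are finitely many types of cells. The skeletal filtration gives a natural finite tower of fibrations whose fibers are products of the spaces $\Omega^{\dim x}\Phi_x(P_S)$ over the cells $x$ of one dimension. Their homotopy groups are tame by the previous paragraph.
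\end{proof}

\begin{cor}\label{cor-emb}
Let $U_S$ be the closure of $P_S\smallsetminus K_S$. For $q\ge1$ the kernel and cokernel of $\pi_q\diff_\partial(U_S)\to\pi_q\diff_\partial(P_S)$ are tame.
\end{cor}

\begin{proof}
The restriction map $\diff_\partial(P_S)\to\emb_\partial(K_S,P_S)$ is a fibration with fiber $\diff_\partial(U_S)$.
\end{proof}

Taking $P=D^d$ and $K=\emptyset$ gives the corresponding statement for a single manifold $P_0$, with finitely generated kernel and cokernel.

\subsection{Handles of index two}
If $M$ and $N$ are both spin, let $Y=D^d$. Otherwise let $Y$ be the total space of the nontrivial linear $D^{d-2}$-bundle over $S^2$. All embeddings below preserve orientations.

\begin{prop}\label{prop-const}
For $q\ge1$ there is a subgroup $A\subset\pi_q\diff_\partial(Y)$, equal to the whole group in the spin case, with these properties.
\begin{itemize}
\item[(i)] All embeddings $Y\to X_S$ induce the same homomorphism $A\to\pi_qG_S$.
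\item[(ii)] The kernel and cokernel of this homomorphism are tame.
\end{itemize}
\end{prop}

\begin{proof}
Since $d\ge6$, homotopic embeddings of a $2$-complex in a $d$-manifold are isotopic. Since $\pi_2\mathrm{SO}(d-2)=0$, it follows that homotopic embeddings of $Y$ are isotopic.

\emph{Step 1.} For a finite set $I$ put
\[ U'_I=Y\nat(S^2\times D^{d-2})^{\natural I}. \]
Attaching a cancelling $3$-handle to each copy of $S^2\times D^{d-2}$ embeds $U'_I$ in $Y\nat(D^d)^{\natural I}\cong Y$. Seen from the boundary, the new handles have index $d-3$. By corollary~\ref{cor-emb},
\begin{equation}\label{eqn-split}
\pi_q\diff_\partial(U'_I)=\pi_q\diff_\partial(Y)\oplus L_I,
\end{equation}
where $L_I$ is the kernel of the map induced by this embedding. The $\FI$-module $L$ is tame, and each $L_I$ is finitely generated.

\emph{Step 2.} In the spin case (i) is clear. Otherwise let $\iota_1,\iota_2\colon Y\to Y\nat Y$ be the two inclusions, and put $A=\ker(\iota_{1*}-\iota_{2*})$. Any two embeddings of $Y$ in $X_S$ can be made disjoint by general position, and then they extend to an embedding of $Y\nat Y$. This proves (i).

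A handle slide identifies $Y\nat Y$ with $U'_I$ for $|I|=1$. After the $3$-handle is attached, $\iota_1$ and $\iota_2$ become homotopic, hence isotopic. So $\iota_{1*}-\iota_{2*}$ takes values in $L_I$, and $\pi_q\diff_\partial(Y)/A$ is finitely generated.

\emph{Step 3.} Choose handle decompositions of $M$ and $N$ with one $0$-handle and no $1$-handles. Let $U_S\subset X_S$ be the boundary connected sum of the parts made of handles of index $0$ and $2$. Its complement is built from the boundary by handles of index at most $d-3$. By corollary~\ref{cor-emb}, it suffices to prove (ii) with $\diff_\partial(U_S)$ in place of $G_S$.

In the non-spin case choose a twisted $2$-handle of $U_S$, and slide all other twisted $2$-handles over it. In either case we obtain $U_S\cong U'_I$, where $I$ is the set of $2$-handles other than the chosen one. By \eqref{eqn-split} and step 2, the map $A\to\pi_q\diff_\partial(U_S)$ is injective with finitely generated cokernel.

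This cokernel is spanned by classes supported in the submanifolds $U'_{I'}$ with $I'\subset I$ and $|I'|\le c$, where $c$ does not depend on $S$. Such a submanifold can be homotoped into $U_{S'}$, where $S'$ consists of the summands containing the handles in $I'$ and the chosen handle. It can therefore be isotoped into $U_{S'}$. Since $|S'|\le c+1$, the cokernel is tame.
\end{proof}

\begin{proof}[Proof of theorem~\ref{thm-thin}]
By (i), the map $A\to\pi_qG_S$ is a morphism from a constant $\FI$-module, and $\Pi_S$ acts trivially on its image. Its kernel is tame, so its image is eventually constant. Its cokernel is tame.
\end{proof}

\subsection{Path components}

\begin{lem}\label{lem-torelli}
The elements of $\Pi_S$ which induce the identity of the integral chain complex of $X_S$, up to chain homotopy, form a tame $\FI$-group.
\end{lem}

\begin{proof}
Write $X=X_S$ and consider the homomorphisms
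\[ \Pi_S\lra\pi_0\haut_\partial(X)\lra\pi_0\haut_*(X) \]
to the groups of relative and of based homotopy automorphisms.

By Cerf's theorem \cite{Ce} and the surgery exact sequence, the kernel of the first is a quotient of an extension of a subgroup of $[(X\times[0,1])/\partial,G/\Or]$ by a quotient of $L_{d+2}(\ZZ)$. This description is natural for embeddings of codimension zero. So that kernel is tame, by the Atiyah--Hirzebruch spectral sequence. The kernel of the second is a quotient of $\pi_d(X)$, which is tame by lemma~\ref{lem-serre}(iii).

It remains to treat the subgroup $\mathcal A\subset\pi_0\haut_*(X)$ of chain homotopically trivial elements. We use a filtration in the style of \cite{DZ}. Let $u_j\colon X\to\tau_{\le j}X$ be the Postnikov projection, and let
\[ \mathcal A_j=\{\psi\in\mathcal A\mid u_j\psi\simeq u_j\}. \]
Then $\mathcal A_1=\mathcal A$ and $\mathcal A_d$ is trivial. The Postnikov fibrations are principal. So for $\psi\in\mathcal A_{j-1}$ we have $u_j\psi=c(\psi)\cdot u_j$, where $c(\psi)$ lies in the quotient of $H^j(X;\pi_jX)$ by the stabilizer of $u_j$. Elements of $\mathcal A$ act trivially on cohomology with any coefficients, so
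\[ u_j\varphi\psi=\psi^*c(\varphi)\cdot u_j\psi=(c(\varphi)+c(\psi))\cdot u_j . \]
Hence $c$ is a homomorphism with kernel $\mathcal A_j$.

For $S\subset T$, the space $X_S$ is a wedge summand of $X_T$. The inclusion and the collapse map make $H^j(X_S;\pi_jX_S)$ a tame $\FI$-module. Both $c$ and the stabilizer are compatible with extension by the identity. So $\mathcal A_{j-1}/\mathcal A_j$ is tame.
\end{proof}

\section{Rigid vs.\ flexible}\label{sec-arith}

\subsection{Preview}
Let $H_S=\tilde H_*(X_S;\QQ)=H_M\oplus H_N^S$, with its nondegenerate intersection form. Let $\Gamma_S$ be the image of $\Pi_S$ in $\GL(H_S)$. For each $S$, only finitely many chain homotopy classes of self-equivalences induce the identity of $H_S$. By lemmas~\ref{lem-torelli} and~\ref{lem-good}, theorem~\ref{thm-good} will follow if we show that $\Gamma$ is good.

We determine $\Gamma$ only up to finite index. Modulo the spherical classes it is \emph{rigid}: a subgroup of finite index does not mix the summands. On the spherical classes it is \emph{flexible}: it acts through large classical groups, to which Borel's theorem applies.

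\subsection{Spherical classes}
We use Sullivan's theorem \cite[Thms.~10.3 and 13.3]{Su} in the following form. Let $\mathbf G_S\subset\GL(H_S)$ be the algebraic group of automorphisms which are induced by automorphisms of a minimal model of $M\#N^{\#S}$, and which preserve the fundamental class and the rational Pontryagin classes. Then $\Gamma_S$ is an arithmetic subgroup of $\mathbf G_S$. Fixing a disk does not change the image of the orientation preserving mapping class group.

Let $H^\sph\subset H$ be the subspace of spherical classes. Let $Z\subset H^\sph$ be the subspace on which all Pontryagin classes vanish.

\begin{lem}\label{lem-lie}
Let $\mathfrak g\subset\End(H)$ be the Lie algebra of $\mathbf G$.
\begin{itemize}
\item[(i)] Every element of $\mathfrak g$ maps each summand of $H_M\oplus H_N^S$ into itself modulo $H^\sph$.
\item[(ii)] Every skew-adjoint endomorphism of $H$ of degree zero with image in $Z$ belongs to $\mathfrak g$.
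\end{itemize}
\end{lem}

\begin{proof}
We use minimal Quillen models. The model $(\mathbb L,\delta)$ of $X_S$ is a free graded Lie algebra on the desuspension of $H$. The spherical classes are the linear parts of its cycles. The model of the closed manifold has one further generator $z$, of degree $d-1$. Elements of $\mathfrak g$ are linear parts of derivations of degree zero which commute with the differential. For degree reasons such a derivation $\theta$ preserves $\mathbb L$.

(i) Since $X_S$ is a wedge, we can take $\mathbb L$ to be the free product of the models $\mathbb L_s$ of the summands, including the one for $M$. Let $s\ne t$, and let $\mathrm{pr}_t\colon\mathbb L\to\mathbb L_t$ be the projection. The map $\mathrm{pr}_t\theta\colon\mathbb L_s\to\mathbb L_t$ commutes with $\delta$. It vanishes on brackets, because $\mathrm{pr}_t$ vanishes on $\mathbb L_s$. If $x$ is a generator of $\mathbb L_s$, then $\delta x$ is a sum of brackets. So $\mathrm{pr}_t\theta x$ is a cycle, and its linear part is spherical.

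(ii) By Stasheff's theorem \cite{Sta}, \cite[Thm.~3.11]{BM}, the model can be chosen so that $\delta z$ is the quadratic element $\omega\in\mathbb L$ dual to the intersection form. Then $\delta$ is a derivation of $\mathbb L$ which kills $\omega$.

Kontsevich's Hamiltonian construction \cite{Ko}, \cite[\S6]{BM} associates to $a,b\in\mathbb L$ a derivation $\theta_{a,b}$ of degree $|a|+|b|-(d-2)$ which kills $\omega$. It is bilinear, and equivariant for all derivations which kill $\omega$. Its linear part is
\begin{equation}\label{eqn-eichler}
x\longmapsto\langle x,\bar a\rangle\bar b\pm\langle x,\bar b\rangle\bar a,
\end{equation}
the skew-adjoint map determined by the linear parts $\bar a$ and $\bar b$.

Let $a$ and $b$ be cycles whose linear parts lie in $Z$ and have complementary dimensions. By equivariance $\theta_{a,b}$ commutes with $\delta$. It extends to the model of the closed manifold by $z\mapsto0$. Its linear part annihilates the Pontryagin classes, so it lies in $\mathfrak g$. The maps \eqref{eqn-eichler} span the space of endomorphisms in (ii).
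\end{proof}

Let $H^\rad=H^\sph\cap(H^\sph)^\perp$, and put
\[ R=H/H^\sph,\qquad V=H^\sph/H^\rad . \]
The form on $V$ is nondegenerate. Since $X_S$ is a wedge, we have $R_S=R_M\oplus R_N^S$ and $V_S=V_M\oplus V_N^S$. Define normal $\FI$-subgroups
\[ \Gamma\supset\Gamma'\supset\Gamma'' \]
as the kernels of the actions on $R$ and on $R\oplus V$.

An isometry which is trivial on $R$ is trivial on the dual space $(H^\sph)^\perp\supset H^\rad$. So $\Gamma''$ acts trivially on the quotients of the filtration $0\subset H^\rad\subset H^\sph\subset H$. The maps $\gamma\mapsto\gamma-1$ then give it a series whose two quotients are subquotients of the $\FI$-module of endomorphisms of the integral lattice in $H$. Hence $\Gamma''$ is tame, and so good.

\subsection{The rigid part}

\begin{prop}\label{prop-rigid}
The $\FI$-group $\Gamma/\Gamma'$ is good.
\end{prop}

\begin{proof}
By lemma~\ref{lem-lie}(i), the block diagonal elements of $\Gamma/\Gamma'\subset\GL(R_M\oplus R_N^S)$ form an $\FI$-subgroup of finite index. Its image in $\GL(R_M)$ is good by lemma~\ref{lem-good}(iii). So it suffices to treat the kernel of that projection. This is an arithmetic $\FI$-subgroup $\Theta_S\subset\GL(R_N)^S$.

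Let $\mathfrak t_S\subset\End(R_N)^S$ be the Lie algebra of its Zariski closure. Its projection to one factor does not depend on the factor, and it increases with $|S|$. For large $S$ it is therefore a fixed Lie algebra $\mathfrak a$, belonging to a connected algebraic group $\mathbf A$.

Given $x\in\mathfrak a$, choose an element of $\mathfrak t_S$ with $s$-th component $x$. Extend it by zero to $S\sqcup\{t\}$, and subtract its image under the transposition of $s$ and $t$. The result has components $x$ and $-x$ at $s$ and $t$, and zero elsewhere. The bracket of $(x,-x,0)$ and $(y,0,-y)$ is $([x,y],0,0)$. So for large $S$,
\[ [\mathfrak a,\mathfrak a]^S\subset\mathfrak t_S\subset\mathfrak a^S . \]

Replace $\Theta_S$ by its subgroup $\Theta_S\cap\mathbf A^S$ of finite index, and let $\mathbf A'$ be the derived group of $\mathbf A$. The image of $\Theta_S$ in $(\mathbf A/\mathbf A')^S$ lies in $C^S$, where $C$ is the image of the integral points of $\mathbf A$. The abelian group $C$ is finitely generated, so the image of $\Theta$ is tame.

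The kernel is an arithmetic subgroup of $(\mathbf A')^S$. For one large set $S_0$, let $K$ be its intersection with one factor, an arithmetic subgroup of $\mathbf A'$. By functoriality the kernel contains $K^S$ whenever $|S|\ge|S_0|$, necessarily with finite index. Apply lemma~\ref{lem-good}.
\end{proof}

\subsection{The flexible part}
If $\gamma\in\Gamma'$, then $\gamma-1$ has image in $H^\sph$. Since $\gamma$ preserves the Pontryagin classes, the image lies in $Z$. By lemma~\ref{lem-lie}(ii), $\Gamma'$ is therefore an arithmetic subgroup of the group of \emph{all} graded isometries $\gamma$ of $H$ with $(\gamma-1)H\subset Z$.

Let $\bar Z$ be the image of $Z$ in $V$. It follows, for instance from \eqref{eqn-eichler}, that $\Gamma'/\Gamma''$ is an arithmetic subgroup of the group of graded isometries of $V$ which fix $\bar Z^\perp$ pointwise. There is at most one Pontryagin class in each degree. So $\bar Z^\perp$ has dimension at most $1$ in each degree, and it is zero in degree $d/2$ if $d/2$ is odd.

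That group of isometries is a product, over $k\le d/2$, of factors acting in degrees $k$ and $d-k$. Filtering by the factors, we are left with $\FI$-groups $\Delta_S$ which are arithmetic subgroups of a single factor. Write $V_S^k$, $V_M^k$ and $V_N^k$ for the parts of degree $k$.

\begin{prop}\label{prop-flex}
If $(M,N)$ is not discordant, then $\Delta$ is good.
\end{prop}

\begin{proof}
If $V_N^k=0$, then lemma~\ref{lem-good}(iii) applies. If $k=d/2$ is even and $V_N^k$ is definite and nonzero, then $V_S^k$ is definite by our hypothesis, and $\Delta_S$ is finite.

In the remaining cases let $\mathbf S_S$ be $\SL(V_S^k)$ if $k<d/2$. If $k=d/2$, let it be $\Sp(V_S^k)$ or $\Spin(V_S^k)$. Its $\QQ$-rank tends to infinity with $|S|$. For the spin group this is because both indices of inertia tend to infinity, and indefinite rational forms in five or more variables are isotropic.

Let $\mathbf E_S\subset\mathbf S_S$ be the stabilizer of the prescribed vectors: at most one vector and one covector for $\SL$, none for $\Sp$, and at most one vector for $\Spin$. Since $\bar Z$ is an $\FI$-submodule, these groups are functorial in $S$. Sufficiently small arithmetic subgroups of $\mathbf E_S$ map isomorphically onto subgroups of finite index in $\Delta_S$. By linear algebra,
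\[ \mathbf E_S=\mathbf L\ltimes\mathbf U . \]
Here $\mathbf L$ is a group of the same kind as $\mathbf S_S$, for a subspace of codimension at most $2$. The group $\mathbf U$ is unipotent, and its abelianization is a sum of at most two standard or dual standard representations of $\mathbf L$.

Now let $F$ be a tame $\Delta$-module, fix $q$, and assume $|S|$ is large.

\emph{Step 1: the coefficients are algebraic.} Choose a small arithmetic subgroup $\Lambda\ltimes U$ of $\mathbf E_S$, and let $\rho$ be its representation on $F_S$. By superrigidity \cite[\S16]{BMS}, \cite{Ma}, a finite dimensional representation of an arithmetic subgroup of $\mathbf L$ agrees with an algebraic one on a subgroup of finite index. So we may assume that $\rho|_\Lambda$ extends to $\mathbf L$.

Shrinking $U$, we may assume that the Zariski closure of $\rho(U)$ is connected. It is nilpotent, so it is the product of a torus and a unipotent group. The connected group $\rho(\mathbf L)$ normalizes the torus, and hence centralizes it. The $\Lambda$-coinvariants of the abelianization of $U$ are finite, so the torus is trivial. Thus $\rho|_U$ is unipotent and extends to $\mathbf U$.

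Arithmetic subgroups of $\mathbf E_S$ are Zariski dense. Therefore the two extensions combine to an algebraic representation of $\mathbf E_S$, and the structure maps $F_S\to F_T$ are $\mathbf E_S$-equivariant.

\emph{Step 2: continuous cohomology.} We use Borel's theorem \cite{Bo}, with a range independent of the coefficients \cite{LS}. If $\mathbf L$ is one of the above classical groups, with $\QQ$-rank large compared to $q$, then restriction
\[ H^j_\ct(\mathbf L(\RR);E)\lra H^j(\Lambda;E) \]
is bijective for $j\le q$, for every arithmetic subgroup $\Lambda$ and every real algebraic representation $E$.

The corresponding statement for $\mathbf U$ holds in all degrees, by van Est's theorem for unipotent groups, and the resulting cohomology groups are algebraic representations of $\mathbf L$. Comparing Hochschild--Serre spectral sequences, we get the same statement for $\Lambda\ltimes U\subset\mathbf E_S(\RR)$.

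Let $C_j(S)$ be the dual of the finite dimensional space $H^j_\ct(\mathbf E_S(\RR);F_S^*\otimes\RR)$. By step 1, $C_j$ is an $\FI$-module. By the transfer there is a natural surjection
\[ C_q(S)\cong H_q(\Lambda\ltimes U;F_S\otimes\RR)\lra H_q(\Delta_S;F_S\otimes\RR). \]
It remains to show that $C_q$ is tame.

\emph{Step 3: Lie algebra homology.} Let $\mathfrak e_S$ be the Lie algebra of the connected Lie group $\mathbf E_S(\RR)$. Van Est's spectral sequence \cite{vE}, dualized, has the form
\[ E^2_{a,b}=C_a(S)\otimes H_b(\mathbf E_S(\RR);\RR)\Longrightarrow H_{a+b}(\mathfrak e_S;F_S\otimes\RR). \]
Here $H_b$ is the homology of the underlying space. The spectral sequence is natural in $S$.

The abutment is tame. Indeed it is computed by the complex $\bigwedge^*\mathfrak e_S\otimes F_S$, and $\mathfrak e_S$ is an $\FI$-submodule of $\End(V_S)\otimes\RR$.

The group $\mathbf E_S(\RR)$ is homotopy equivalent to $\mathbf L(\RR)$. The maps $\mathbf L(\RR)\to\mathbf S_S(\RR)\to\mathbf S_T(\RR)$ are standard inclusions of classical groups of large rank, so they induce isomorphisms in $H_b$. Hence $H_b(\mathbf E_S(\RR);\RR)$ is eventually constant and finite dimensional.

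Suppose that $C_{a'}$ is tame for all $a'<a$. Then $E^2_{a,0}$ is built from a quotient of the abutment and from subquotients of the tame modules $E^2_{a-r,r-1}$ with $r\ge2$. So $C_a=E^2_{a,0}$ is tame.
\end{proof}

\subsection{The end}

\begin{proof}[Proof of theorem~\ref{thm-good}]
The kernel of $\Pi\to\Gamma$ is good, and so is $\Gamma''$. The quotient $\Gamma'/\Gamma''$ is good by proposition~\ref{prop-flex}, and $\Gamma/\Gamma'$ is good by proposition~\ref{prop-rigid}. Extensions of good $\FI$-groups are good.
\end{proof}

This completes the proof of theorem~\ref{thm-main}.

\section{Two complements}\label{sec-compl}

\subsection{A discordant pair}

\begin{proof}[Proof of theorem~\ref{thm-fail}]
Let $d=4k\ge8$, and let $M$ be the connected sum of two copies of $S^{2k}\times S^{2k}$. Let $N$ be a closed, $(2k-1)$-connected, almost parallelizable manifold whose intersection form is a sum of $r\ge1$ copies of the positive definite form $E_8$. Such a manifold is obtained by capping off a boundary connected sum of plumbings \cite{KM}.

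The intersection lattice $L$ of $X_g$ is even and unimodular, of signature $(n,2)$ with $n=8rg+2$. Here $Z=H$, so $\Gamma_g$ has finite index in $\Or(L)$ by lemma~\ref{lem-lie}(ii).

\emph{Step 1: the orthogonal group.} Let $D$ be the Hermitian symmetric space of negative definite planes in $L\otimes\RR$. Let $\Or^+\subset\Or(L)$ be the subgroup which acts holomorphically. The quotient $\Or^+\backslash D$ is a quasi-projective orbifold of complex dimension $n$.

By Bruinier \cite{Br}, its Heegner divisors span a subspace of the rational Picard group of dimension $1+\dim S_{1+n/2}$. Here $S_w$ is the space of cusp forms of weight $w$ for $\SL_2(\ZZ)$. The rational Picard group embeds in $H^2(\Or^+;\QQ)$; see \cite{BLMM}.

Let $\lambda\in H^2(\Or^+;\QQ)$ be the class of the Hodge line bundle, which is ample on the Baily--Borel compactification. The boundary of that compactification has dimension at most $1$. So its intersection cohomology agrees with $H^j(\Or^+;\QQ)$ for $j<n-1$. By the hard Lefschetz theorem, multiplication by $\lambda$ is injective from $H^2$ to $H^4$.

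An element of $\Or(L)\smallsetminus\Or^+$ acts antiholomorphically and preserves each Heegner divisor. It therefore negates both $\lambda$ and the classes of these divisors, and it fixes their products. Consequently
\[ \dim H^4(\Gamma_g;\QQ)\ge\dim H^4(\Or(L);\QQ)\ge\dim S_{4rg+2}\ge g/3-2 . \]

\emph{Step 2: the diffeomorphism group.} The kernel of $\Pi_g\to\Gamma_g$ is finite. To see this, inspect the proof of lemma~\ref{lem-torelli}. The space $X_g$ is homotopy equivalent to a wedge of $2k$-spheres, so $\mathcal A$ is trivial. The groups $\pi_{4k}(X_g)$, $L_{4k+2}(\ZZ)$, $\pi_{2k+1}(G/\Or)$ and $\pi_{4k+1}(G/\Or)$ are finite. Hence $H^4(\Pi_g;\QQ)=H^4(\Gamma_g;\QQ)$.

Since $d$ is even, the homotopy groups of $\diff_\partial(D^d)$ are finitely generated \cite[Thm.~A]{Ku}. By proposition~\ref{prop-const} and lemma~\ref{lem-serre}, the universal cover $Z_g$ of $BG_g$ has tame homology. In the spectral sequence of that cover, the kernel of $H^4(\Pi_g;\QQ)\to H^4(BG_g;\QQ)$ is built from subquotients of
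\[ H^1(\Pi_g;H^2(Z_g;\QQ))\qquad\text{and}\qquad H^0(\Pi_g;H^3(Z_g;\QQ)). \]
The first group vanishes. Indeed $\Gamma_g$ is an arithmetic group of rank two, so by superrigidity its finite dimensional representations are semisimple. By lemma~\ref{lem-inner}, the second group is dual to a quotient of the symmetric group coinvariants of the tame module $H_3(Z_g;\QQ)$. Its dimension is therefore bounded as $g$ grows.
\end{proof}

\subsection{Integer coefficients}

\begin{proof}[Proof of theorem~\ref{thm-int}]
Choose a small disk in $\partial X_S$, away from the summands. Let $\mathcal E_S$ be the monoid of self-embeddings of $X_S$ which fix the boundary outside that disk and are isotopic as such to elements of $G_S$. The Weiss fiber sequence
\[ B\diff_\partial(D^d)\lra BG_S\lra B\mathcal E_S \]
is natural in $S$; see \cite[Rem.~2.1.3]{We} and \cite[\S4]{Ku}. It can be delooped to the right \cite{Ku}, so $\pi_0\mathcal E_S$ acts trivially on the homology of the fiber. By the Serre spectral sequence, it suffices to prove integral stability for $B\mathcal E_S$.

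We are in the spin case of proposition~\ref{prop-const}, and $\pi_0\diff_\partial(D^d)$ is finite. So $\pi_j\mathcal E_S$ is tame for $j\ge1$. The homology of $X_S$ is torsion free, so the kernel of $\pi_0\mathcal E_S\to\Gamma_S$ is tame by lemma~\ref{lem-torelli}. Let $T_S$ be the corresponding cover of $B\mathcal E_S$. By lemma~\ref{lem-serre}(ii), each $H_j(T_S;\ZZ)$ is tame. Nothing in section~\ref{sec-calc} that we use here requires small sets to be discarded, so these $\FI$-modules are finitely generated.

By duality, an element of $\Gamma_g$ is determined by its action on $H_p(X_g;\ZZ)=\ZZ^g$. Handle slides and reflections of the boundary connected sum of $g$ copies of $S^p\times D^{q+1}$ realize all automorphisms of $\ZZ^g$. Thus $\Gamma_g=\GL_g(\ZZ)$.

A diffeomorphism supported in $h$ new summands commutes with $\mathcal E_g$. So $\GL_h(\ZZ)$ acts trivially on the image of $H_j(T_g;\ZZ)$ in $H_j(T_{g+h};\ZZ)$. By lemma~\ref{lem-inner}, the $\FI$-structure is the one given by permutation matrices. Hence $g\mapsto H_j(T_g;\ZZ)$ is a coefficient system of finite degree in the sense of \cite[\S4]{RWW}.

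Van der Kallen's theorem \cite{vdK}, \cite[\S5.3]{RWW} says that for such a system $F$ and each $i$, the groups $H_i(\GL_g(\ZZ);F_g)$ stabilize. The spectral sequence of the cover $T_g\to B\mathcal E_g$ completes the proof.
\end{proof}

\begin{thebibliography}{99}
\bibitem{BMS} H.~Bass, J.~Milnor, J.-P.~Serre, \emph{Solution of the congruence subgroup problem for $SL_n$ $(n\ge3)$ and $Sp_{2n}$ $(n\ge2)$}, Publ. Math. IH\'ES 33 (1967).
\bibitem{BLMM} N.~Bergeron, Z.~Li, J.~Millson, C.~Moeglin, \emph{The Noether--Lefschetz conjecture and generalizations}, Invent. Math. 208 (2017).
\bibitem{BM} A.~Berglund, I.~Madsen, \emph{Rational homotopy theory of automorphisms of manifolds}, Acta Math. 224 (2020).
\bibitem{Bo} A.~Borel, \emph{Stable real cohomology of arithmetic groups}, Ann. Sci. \'ENS 7 (1974); part II in: Manifolds and Lie groups, Birkh\"auser, 1981.
\bibitem{Br} J.~H.~Bruinier, \emph{On the rank of Picard groups of modular varieties attached to orthogonal groups}, Compositio Math. 133 (2002).
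\bibitem{BKK} M.~Bustamante, M.~Krannich, A.~Kupers, \emph{Finiteness properties of automorphism spaces of manifolds with finite fundamental group}, arXiv:2103.13468.
\bibitem{Ce} J.~Cerf, \emph{La stratification naturelle des espaces de fonctions diff\'erentiables r\'eelles et le th\'eor\`eme de la pseudo-isotopie}, Publ. Math. IH\'ES 39 (1970).
\bibitem{Ch} T.~Church, \emph{Homological stability for configuration spaces of manifolds}, Invent. Math. 188 (2012).
\bibitem{CEF} T.~Church, J.~Ellenberg, B.~Farb, \emph{FI-modules and stability for representations of symmetric groups}, Duke Math. J. 164 (2015).
\bibitem{CEFN} T.~Church, J.~Ellenberg, B.~Farb, R.~Nagpal, \emph{FI-modules over Noetherian rings}, Geom. Topol. 18 (2014).
\bibitem{DZ} E.~Dror, A.~Zabrodsky, \emph{Unipotency and nilpotency in homotopy equivalences}, Topology 18 (1979).
\bibitem{Dw} W.~G.~Dwyer, \emph{Twisted homological stability for general linear groups}, Ann. of Math. 111 (1980).
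\bibitem{vE} W.~T.~van Est, \emph{Une application d'une m\'ethode de Cartan--Leray}, Indag. Math. 17 (1955).
\bibitem{GRW} S.~Galatius, O.~Randal-Williams, \emph{Homological stability for moduli spaces of high dimensional manifolds.~I}, J. Amer. Math. Soc. 31 (2018).
\bibitem{GK} T.~Goodwillie, J.~Klein, \emph{Multiple disjunction for spaces of smooth embeddings}, J. Topol. 8 (2015).
\bibitem{GW} T.~Goodwillie, M.~Weiss, \emph{Embeddings from the point of view of immersion theory.~II}, Geom. Topol. 3 (1999).
\bibitem{Gr} M.~Grey, \emph{On rational homological stability for block automorphisms of connected sums of products of spheres}, Algebr. Geom. Topol. 19 (2019).
\bibitem{Ha} J.~Harer, \emph{Stability of the homology of the mapping class groups of orientable surfaces}, Ann. of Math. 121 (1985).
\bibitem{HW} A.~Hatcher, N.~Wahl, \emph{Stabilization for mapping class groups of $3$-manifolds}, Duke Math. J. 155 (2010).
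\bibitem{vdK} W.~van der Kallen, \emph{Homology stability for linear groups}, Invent. Math. 60 (1980).
\bibitem{KM} M.~Kervaire, J.~Milnor, \emph{Groups of homotopy spheres.~I}, Ann. of Math. 77 (1963).
\bibitem{KL} H.~Konno, J.~Lin, \emph{Homological instability for moduli spaces of smooth $4$-manifolds}, arXiv:2211.03043.
\bibitem{Ko} M.~Kontsevich, \emph{Formal (non)commutative symplectic geometry}, in: The Gelfand Mathematical Seminars 1990--1992, Birkh\"auser, 1993.
\bibitem{KK} M.~Krannich, A.~Kupers, \emph{The Disc-structure space}, Forum Math. Pi 12 (2024).
\bibitem{Ku} A.~Kupers, \emph{Some finiteness results for groups of automorphisms of manifolds}, Geom. Topol. 23 (2019).
\bibitem{KuM} A.~Kupers, J.~Miller, \emph{Representation stability for homotopy groups of configuration spaces}, J. Reine Angew. Math. 737 (2018).
\bibitem{KRW} A.~Kupers, O.~Randal-Williams, \emph{The cohomology of Torelli groups is algebraic}, Forum Math. Sigma 8 (2020).
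\bibitem{LS} J.-S.~Li, B.~Sun, \emph{Low degree cohomologies of congruence groups}, Sci. China Math. 62 (2019).
\bibitem{LiSa} E.~Lindell, B.~Saleh, \emph{Representation stability for homotopy automorphisms}, Algebr. Geom. Topol. 24 (2024).
\bibitem{Ma} G.~A.~Margulis, \emph{Discrete subgroups of semisimple Lie groups}, Springer, 1991.
\bibitem{Pe} N.~Perlmutter, \emph{Homological stability for the moduli spaces of products of spheres}, Trans. Amer. Math. Soc. 368 (2016).
\bibitem{RWW} O.~Randal-Williams, N.~Wahl, \emph{Homological stability for automorphism groups}, Adv. Math. 318 (2017).
\bibitem{Sta} J.~Stasheff, \emph{Rational Poincar\'e duality spaces}, Illinois J. Math. 27 (1983).
\bibitem{Sto} R.~Stoll, \emph{The stable cohomology of self-equivalences of connected sums of products of spheres}, Forum Math. Sigma 12 (2024).
\bibitem{Su} D.~Sullivan, \emph{Infinitesimal computations in topology}, Publ. Math. IH\'ES 47 (1977).
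\bibitem{Ti} U.~Tillmann, \emph{Homology stability for symmetric diffeomorphism and mapping class groups}, Math. Proc. Cambridge Philos. Soc. 160 (2016).
\bibitem{We99} M.~Weiss, \emph{Embeddings from the point of view of immersion theory.~I}, Geom. Topol. 3 (1999).
\bibitem{We} M.~Weiss, \emph{Dalian notes on rational Pontryagin classes}, arXiv:1507.00153.
\end{thebibliography}

\end{document}
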